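\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sL}{\mathsf{L}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title[Shear flows with critical points of arbitrary order]{On the stability of shear flows with critical points of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the sharp rates of linear inviscid damping and vorticity depletion for spectrally stable shear flows with finitely many critical points of any finite order, in a periodic channel or on a torus. At an interior critical point of order $n\ge3$, generic perturbations are not depleted: the limiting vorticity is amplified by a universal factor, which equals $2-n$ for even $n$. If $n\ge3$ is the largest order, the two velocity components decay in $L^2$ like $t^{-3/(2n)}$ and $t^{-5/(2n)}$. For non-degenerate critical points we prove the optimal quadratic depletion for $C^5$ profiles, and show that it can fail for $C^4$ profiles.
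\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A perturbation of a stable shear flow in a two dimensional ideal fluid is stretched by the background, and its velocity decays although there is no dissipation. For monotonic flows this ``inviscid damping'' is well understood. The horizontal and vertical velocities decay like $t^{-1}$ and $t^{-2}$ in the linearized problem \cite{WZZ1,Jia}, and nonlinear results are available \cite{BM,IJacta,MZ}.

Near a critical point of the profile the stretching is weak. Bouchet and Morita \cite{Bouchet} predicted that the same rates persist, because the vorticity tends to zero on the critical line. This ``vorticity depletion'' was proved by Wei, Zhang and Zhao \cite{WZZ2,WZZ3}; see \cite{BCV,IJ} for vortices. For a channel flow with one critical point $y_*$ and no symmetry, Ionescu, Iyer and Jia \cite{IIJ} split the vorticity into two parts, of sizes $|y-y_*|^{7/4}$ and $t^{-7/8}$, and asked whether $|y-y_*|^2$ and $t^{-1}$ can be reached. Bian and Grenier \cite{BG1} bounded the limiting profile with a logarithmic loss, and Beekie, Chen and Jia \cite{BCJ1} came within an arbitrarily small power on the torus. The optimal rates were obtained for the Kolmogorov flow in \cite{CJWZ}, and recently by Beekie, Chen and Jia \cite{BCJ2} for $C^6$ flows on the torus with two critical points.

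These results concern non-degenerate interior critical points. At points of higher order, Bian and Grenier \cite{BG2} estimated the local solutions of the homogeneous Rayleigh equation, and they remark in \cite{BG1} that such points should be accessible to their method. To our knowledge it was not known what the decay rates are, or whether depletion occurs.

In this paper we answer both questions for all spectrally stable flows of finite type, in particular for all non-constant real analytic ones. The critical points may have different orders, may share a critical value, and may lie on the boundary.

\subsection{Main equations}
Let $I$ be the interval $[0,1]$ or a circle of any length. On the circle, boundary conditions are omitted, $H^1_0$ means $H^1$, and $|y-z|$ is the distance. The Euler equation on $\T\times I$, linearized at $(b(y),0)$, is
\begin{equation}\label{main}
\p_t\omega+b\,\p_x\omega-b''\p_x\psi=0,\quad \Delta\psi=\omega,\quad \psi|_{y\in\p I}=0,\quad (u^x,u^y)=(-\p_y\psi,\p_x\psi).
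\end{equation}
We consider real solutions for which $\omega$ and $\psi$ have zero average in $x$, and write $\omega_0=\omega|_{t=0}$.

\subsection{The main results}

\begin{assumption}\label{A}
(1) For some integer $N\ge2$ we have $b\in C^{2N+1}(I)$, and $b',\dots,b^{(N)}$ have no common zero.

(2) For $k\in\Z\setminus\{0\}$, the operator $L_k=b+b''(k^2-\p_y^2)^{-1}$ has no eigenvalue outside $b(I)$ and no generalized embedded eigenvalue (Definition \ref{emb}).
\end{assumption}

In the settings of \cite{IIJ,BCJ2}, condition (2) follows from the spectral assumption made there. It also holds for $b=(y-y_0)^n$ with $y_0\in[0,1]$ and $n\geq2$; see Remark \ref{examples}.

Let $S$ be the finite set consisting of the critical points of $b$ and the endpoints of $I$. The \emph{order} $n_a$ of $a\in S$ is the least $n\geq1$ with $b^{(n)}(a)\ne0$. Let $I_a$ be the set of points of $I$ for which $a$ is a nearest point of $S$.

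The rates depend on the order $m_a$ to which $\omega_0$ vanishes at $y=a$. Choose $m_a\in\{0,\dots,2n_a-2\}$ for interior $a$, and $m_a=0$ for $a\in\p I$. General data correspond to $m_a=0$ for all $a$. Set
\begin{equation}\label{defj}
j_a=\begin{cases}n_a&\text{if $a\notin\p I$ and }m_a\in\{n_a-2,n_a-1\},\\ m_a&\text{otherwise,}\end{cases}
\qquad \gamma_a=\frac{j_a+1}{n_a},
\end{equation}
and $\gamma=\min\{1,\min_a\gamma_a\}$.

\begin{theorem}\label{thm}
Suppose that Assumption \ref{A} holds, that $\|\omega_0\|_{H^{2N}(\T\times I)}\le1$, and that $\p_y^p\omega_0(\cdot,a)=0$ for $a\in S$ and $0\le p<m_a$. For $t\ge1$ and $y\in I_a$ write $n=n_a$, $j=j_a$ and $r=|y-a|+t^{-1/n}$.

(i) Inviscid damping estimates:
\begin{align}
|\psi|+|u^y|&\lesssim t^{-2}r^{j+2-2n}+t^{-1-\gamma_a}r^{1-n}+t^{-1-\gamma},\label{th1}\\
|u^x|&\lesssim t^{-1}r^{j+1-n}+t^{-1-\gamma/2}.\label{th2}
\end{align}

(ii) Vorticity depletion estimates: we have $\omega=\omega_{\rm loc}+\omega_{\rm nloc}$, where $\omega_{\rm loc}(t,x,y)=\omega_\infty(x-tb(y),y)$ and
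\begin{equation}\label{th3}
|\omega_{\rm loc}|\lesssim|y-a|^{j},\qquad
|\omega_{\rm nloc}|\lesssim\begin{cases}t^{-1}r^{j-n}&\text{if $n\ge2$ and }|y-a|\le r_0,\\ t^{-\gamma}&\text{otherwise.}\end{cases}
\end{equation}
The constant $r_0>0$ and the implied constants depend only on $b$ and $N$.
\end{theorem}

\begin{corollary}\label{cor}
Under the same hypotheses, for $t\geq1$ and $p\in\{2,\infty\}$,
\begin{equation}\label{Lp}
\|u^x\|_{L^p}\lesssim t^{-1}+\sum_{b'(a)=0}t^{-\frac{j_a+1+1/p}{n_a}},\qquad
\|u^y\|_{L^p}\lesssim t^{-2}+\sum_{b'(a)=0}t^{-\frac{j_a+2+1/p}{n_a}}.
\end{equation}
In particular, the following holds for general data.

(i) If all critical points are interior and non-degenerate (so we may take $N=2$), then
\[
|\psi|+|u^y|\lesssim t^{-2},\qquad|u^x|\lesssim t^{-1},\qquad|\omega_{\rm loc}|\lesssim|b'(y)|^2,\qquad|\omega_{\rm nloc}|\lesssim t^{-1}.
\]

(ii) If the largest order is $n\ge3$, then $\omega$ is bounded and
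\[
\|u^x\|_{L^2}\lesssim t^{-\frac3{2n}},\quad\|u^y\|_{L^2}\lesssim t^{-\frac5{2n}},\quad\|u^x\|_{L^\infty}\lesssim t^{-\frac1n},\quad\|u^y\|_{L^\infty}\lesssim t^{-\frac2n}.
\]
\end{corollary}

The next theorem shows that \eqref{Lp} and the bound on $\omega_{\rm loc}$ are sharp for every choice of the $m_a$. Define
\begin{equation}\label{kappa}
\kappa_{n,j}=\frac{j+2-n}{j+1}\Big(1-\frac{s_{j+2}}{s_1}\Big),\qquad s_p=\sum_{0\le l<n/2}e^{2\pi ilp/n}.
\end{equation}
A subscript $k$ denotes the $k$-th Fourier coefficient in $x$.

\begin{theorem}\label{sharp}
Suppose that Assumption \ref{A} holds. Let $a$ be a critical point of order $n$, let $\xi=y-a$, and let $\omega_0=2\Re(e^{ikx}\omega_{0k}(y))$ with $k\geq1$ and $\omega_{0k}\in H^{2N}(I)$.

(a) Suppose that $\omega_{0k}=A\xi^j+O(|\xi|^{j+1})$ with $A\ne0$. Here $0\le j\le2n-3$ and $j\notin\{n-2,n-1\}$ if $a$ is interior, and $j=0$ if $a\in\p I$. Then $\omega_{\infty,k}(y)/(A\xi^j)$ has nonzero one-sided limits at $a$. For interior $a$ the limit is $\kappa_{n,j}$ on a side where $b>b(a)$, and $\overline{\kappa_{n,j}}$ on a side where $b<b(a)$.

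(b) Let $a$ be interior and $j=2n-2$. There is $\omega_{0k}$, supported in $I_a$ and away from $a$, such that $\omega_{\infty,k}(y)/\xi^{j}$ has a nonzero limit as $\xi\to0+$.

(c) In both cases, for $p\in\{2,\infty\}$ and all large $t$,
\[
\|u^x\|_{L^p}\gtrsim t^{-1}+t^{-\frac{j+1+1/p}{n}},\qquad\|u^y\|_{L^p}\gtrsim t^{-2}+t^{-\frac{j+2+1/p}{n}}.
\]

(d) If $a$ is interior, $n=2$ and $\omega_{0k}=\xi^2+O(|\xi|^3)$, then $\limsup_{t\to\infty}t|\omega_k(t,a)|>0$.
\end{theorem}

For $j=0$ the constants are
\begin{equation}\label{kappa0}
\kappa_{n,0}=2-n\quad(n\ge4\text{ even}),\qquad \kappa_{n,0}=(2-n)\,e^{\frac{i\pi}{2n}}\,\frac{\cos(\pi/2n)}{\cos(\pi/n)}\quad(n\ge3\text{ odd}).
\end{equation}
So the classical depletion can be read as the case $n=2$ of the factor $2-n$. At every interior degenerate critical point, vorticity that is initially present is amplified.

Finally, the endpoint asked for in \cite{IIJ} is false under the hypothesis $b\in C^4$ of that paper.

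\begin{proposition}\label{C4}
There are $b\in C^4([0,1])$ with $b''>0$ and $b'(1/2)=0$, satisfying Assumption \ref{A}(2), and a smooth $\omega_0$, such that for all small $\xi\ne0$,
\[
\limsup_{t\to\infty}\|\omega(t,\cdot,1/2+\xi)\|_{L^\infty(\T)}\gtrsim\xi^2\log\log(1/|\xi|).
\]
\end{proposition}

\subsection{Remarks and main ideas of proof}
\emph{First}, Corollary \ref{cor}(i) gives the optimal rates in the channel. It also contains the main theorem of \cite{BCJ2}, with $C^5$ in place of $C^6$ and the same $H^4$ data. We do not treat the derivative bounds on the profile that are also proved in \cite{BCJ2}. \emph{Second}, if all critical points are interior and $m_a=2n_a-2$, we recover the rates $t^{-1}$, $t^{-2}$ and $|\omega_{\rm loc}|\lesssim|b'|^2$, whatever the orders are. \emph{Third}, even without depletion, the $L^2$ rate $t^{-3/(2n)}$ is faster than the mixing rate $t^{-1/n}$ of a passive scalar \cite{BCZ}. We have not optimized the regularity of the data.

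The proof is based on the Rayleigh equation with a complex spectral parameter $c$. As in \cite{WZZ2,IIJ}, we prove a limiting absorption principle by compactness, using the favorable sign of the potential near a critical point \cite{IJ,IIJ}. The blow-up limits are the flows $y^n$, which are stable by a Fj{\o}rtoft--Arnold identity. The classical explicit solutions for $k=0$, used also in \cite{BG2,BCJ2}, then give a sharp bound on the full Green's function, uniformly in $k$. We treat the endpoints of $I$ as singular points of order one.

Some Taylor coefficients of the data produce a response that is affine in $c$, and we subtract it. This explains the jump in \eqref{defj}. It also removes a logarithm at $j=2n-2$; for $n=2$, the fact that this logarithm drops out at the critical layer is the key observation of \cite{BCJ2}.

For the derivatives in $c$ we commute with a ``good derivative'', as in \cite{BCJ1}. We stay on the line $\Im c=1/(kt)$ and take three derivatives. This leaves room for a small loss at each step, so we need neither singular expansions nor cancellations between the two sides of the spectrum.

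\subsection{Notations}
In Sections \ref{rep}--\ref{final} the implied constants are independent of $k$, $c$ and $t$. The letter $\theta$ denotes small constants depending on $b$, and $\langle s\rangle=1+|s|$. At a point $y\in I_a$ we write $\xi=y-a$, and we drop the index $a$ from $n_a$, $j_a$ and $\delta_a$ (defined below). Primes denote derivatives in $y$.

\section{Spectral property and representation formula}\label{rep}

\begin{definition}\label{emb}
Let $\lambda\in b(I)$ and $S_\lambda=\{a\in S:b(a)=\lambda\}$. We call $\lambda$ a generalized embedded eigenvalue of $L_k$ if some nonzero $v\in H^1_0(I)$ vanishes on $S_\lambda$ and satisfies
\begin{equation}\label{emb2}
-v''+k^2v+\frac{b''v}{b-\lambda-i0}=0\quad\text{in the interior of }I\setminus S_\lambda.
\end{equation}
Here $(b-\lambda-i0)^{-1}$ is the principal value plus a point mass $i\pi/|b'(z)|$ at each zero $z$ of $b-\lambda$.
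\end{definition}

\begin{remark}\label{examples}\upshape
Let $J$ be an open interval on which $b\ne\lambda$. For $v\in C_c^\infty(J)$,
\[
\int_J|v'|^2+\frac{b''}{b-\lambda}|v|^2=\int_J(b-\lambda)^2\Big|\Big(\frac v{b-\lambda}\Big)'\Big|^2\ge0.
\]
By Hardy's inequality the left side is nonnegative on $H^1_0(J)$, so \eqref{emb2} has no nonzero solution there. Hence a critical value with only one preimage is never a generalized embedded eigenvalue. For non-critical values our definition is that of \cite{IIJ,BCJ2}.

Now let $I=[0,1]$, and let $b=(y-y_0)^n$ or $b''>0$. Testing \eqref{emb2} with $\overline v$ and taking the imaginary part shows that $v$ vanishes wherever $b=\lambda$. So $v=0$. Non-real eigenvalues are excluded by the identity \eqref{arnold} below in the first case, and by Rayleigh's criterion in the second.
\end{remark}

Since the solution is real, it suffices to consider $k\ge1$. We fix $k$, drop it from $\omega_k,\psi_k,\omega_{0k}$, and use the time $\tau=kt$. Then $\omega=\psi''-k^2\psi$ and
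\begin{equation}\label{duh}
e^{i\tau b}\omega(\tau)=\omega_0+ib''\int_0^\tau e^{isb}\psi(s)\,ds.
\end{equation}
On $C(I)$ the operator $L_k$ is a compact perturbation of multiplication by $b$. It therefore has no spectrum in $\Im c>0$, and $\omega$ grows subexponentially. For $\Im c>0$ we may thus define
\[
\Psi(y,c)=i\int_0^\infty e^{ic\tau}\psi(\tau,y)\,d\tau.
\]
This function is holomorphic in $c$, vanishes on $\p I$, and solves the Rayleigh equation
\begin{equation}\label{ray}
\cR_c\Psi:=(b-c)(\Psi''-k^2\Psi)-b''\Psi=\omega_0.
\end{equation}
We write $\cR_c=-(b-c)\cL_c$, where $\cL_c=-\p_y^2+k^2+V$ and $V=b''/(b-c)$. Fourier inversion gives, for $p\in\{0,1\}$ and $m\ge1$,
\begin{equation}\label{inv}
|\p_y^p\psi(\tau,y)|\lesssim\tau^{-m}\int_{\Im c=1/\tau}|\p_y^p\p_c^m\Psi(y,c)|\,|dc|.
\end{equation}
If $C_0$ is large, a Neumann series and Cauchy's estimates give
\begin{equation}\label{large}
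\|\p_c^m\Psi(\cdot,c)\|_{C^1}\lesssim|c|^{-m-1}\|\omega_0\|_{L^\infty}\qquad(|c|\ge C_0,\ m\le3).
\end{equation}
From now on $|c|\le C_0$ and $\epsilon:=\Im c>0$.

\section{Weights and critical layers}\label{layers}

For $a\in S$ let
\[
d_a=|b(a)-c|,\qquad\delta_a=d_a^{1/n_a},\qquad\sigma_a(y)=\min\{1,k(|y-a|+\delta_a)\}.
\]
On $I_a$ define
\begin{gather*}
\rho=|\xi|+\delta,\qquad\ell=\min\{\rho,1/k\},\qquad d=|b-c|,\\
\Lambda=d+\rho^{n-1}\ell,\qquad\Xi=\Lambda/d,\qquad\sL=1+\log\Xi.
\end{gather*}
Thus $\ell$ is the local scale in $y$, and $\Lambda$ is the local scale in $c$. On $I_a$ we have
\begin{equation}\label{basic}
\begin{gathered}
|b-b(a)|\approx|\xi|^n,\qquad|b'|\approx|\xi|^{n-1},\qquad|b^{(p)}|\lesssim\rho^{n-p}\quad(1\le p\le5),\\
\epsilon\le d\le\Lambda\lesssim\rho^n,\qquad \ell\approx k^{-1}\textstyle\prod_{a'\in S}\sigma_{a'}.
\end{gathered}
\end{equation}
Moreover $\Lambda\approx\rho^n$ if $k\rho\lesssim1$, and $d\approx\rho^n$ if $|\xi|\ge R_0\delta$ with $R_0$ large. Where two cells $I_a$ meet, $\rho\approx1$ and the two definitions are comparable. The weights $\rho,\ell,\Lambda,\sigma_a$ change by bounded factors over distances $\theta\ell$.

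Let $Z$ be the set of $z\in I$ with $b(z)=\Re c$ and $\epsilon\le\theta\rho(z)^{n-1}\ell(z)$. If $d\ll\rho^n$ at some point, then $|\xi|\approx\delta\approx\rho$ there, by \eqref{basic}. In particular this holds on $Z$. Also, any two points of $Z$ are separated by a point of $S$.

We may therefore choose boundedly many disjoint intervals $J_z$, centered at the points $z\in Z$, of length $\approx\ell(z)$ and at distance $\gtrsim\rho(z)$ from $S$. We call them the \emph{layers}. On $J_z$,
\[
|\xi|\approx\delta,\qquad|b'|\approx\rho^{n-1}\approx\Lambda/\ell,\qquad d\approx\epsilon+\rho^{n-1}|y-z|.
\]
Consequently
\begin{equation}\label{layerint}
\int_{J_z}\Xi\lesssim\ell\log(2+\Lambda/\epsilon),\qquad\int_{J_z}\sL^2\lesssim\ell.
\end{equation}
A point where $d\ll\rho^{n-1}\ell$ lies at distance $\ll\ell$ from $Z$. So $\Xi\lesssim1$ outside the middle halves of the layers. Fix $\chi_z\in C_c^\infty(J_z)$, equal to $1$ on the middle half, with $|\chi_z^{(p)}|\lesssim\ell^{-p}$.

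\begin{lemma}\label{loc}
(i) If $h\in W^{1,1}_0(J_z)$, then
$\displaystyle\Big|\int\frac h{b-c}\Big|\lesssim\rho^{1-n}\int(|h'|+\ell^{-1}|h|)\,\sL$.

(ii) Suppose that $|v|\le A$ and $|v''|\le A\ell^{-2}\Xi$ within distance $\theta\ell(y)$ of $y$. Then $|v'(y)|\lesssim A\ell^{-1}\sL(y)$. The same holds if $v''$ also contains a point mass of size $\lesssim A/\ell$.
\end{lemma}

\begin{proof}
For (i), integrate by parts using
\begin{equation}\label{log}
\frac1{b-c}=\frac1{b'}\,\p_y\log\frac{b-c}{\Lambda(z)}.
\end{equation}
For (ii), there is an interval of length $\approx\ell$ with endpoint $y$ on which $\int\Xi\lesssim\ell\,\sL(y)$; if $y\in J_z$, take it pointing away from $z$. Compare $v'(y)$ with the mean of $v'$ over this interval.
\end{proof}

Next fix $a\in S$. Let $U_s=\{y\in I:|y-a|\le s\}$, where
\begin{equation}\label{srange}
R_0\delta\le s\le\theta_0/k,
\end{equation}
with $R_0$ large and $\theta_0$ small. Put $\beta=b^{(n)}(a)/n!$ and $B(Y)=\beta Y^n$. Let $\Omega=\R$ if $a$ is interior, and let $\Omega$ be the half-line pointing into $I$ if $a\in\p I$. For $|\zeta|=1$, $\Im\zeta\ge0$ and $0\le p\le2n-2$, set
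\[
\cI_p(\zeta)=\int_\Omega\frac{Y^p\,dY}{(B(Y)-\zeta-i0)^2}.
\]
If $\Omega=\R$, the residue theorem gives
\begin{equation}\label{res}
\cI_p(\zeta)=\frac{2\pi i\,(p+1-n)}{n^2\zeta^2}\sum_Y Y^{p+1},
\end{equation}
where $Y$ runs over the roots of $B(Y)=\zeta+i0$ in the upper half-plane. If $\Omega=(0,\infty)$ and $\beta>0$, scaling gives
\begin{equation}\label{half}
\cI_p(\zeta)=C_{n,p}\,\beta^{-\frac{p+1}n}(-\zeta)^{\frac{p+1}n-2},\qquad C_{n,p}>0,\quad\arg(-\zeta)\in[-\pi,0].
\end{equation}
The other half-line cases follow by symmetry. In all cases $\cI_0(\zeta)\ne0$. Indeed, for $p=0$ the sum in \eqref{res} has a single term if $n=2$, and has positive imaginary part if $n\ge3$.

\begin{lemma}\label{sing}
Assume \eqref{srange}.

(i) Suppose that $|P|+\rho|P'|\le A\rho^\mu$ on $U_s$, and that either $|P''|\le A\rho^{\mu-2}$ or $|P'|\le A\rho^{\mu-1}/\Xi$. If $y_1,y\in U_s$ and $y_1$ is not in a layer, then
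\[
\Big|\int_{y_1}^y\frac P{(b-c)^2}\Big|\lesssim A\,\Xi(y)\Big|\int_{y_1}^y\rho^{\mu-2n}\Big|.
\]

(ii) If $\delta\to0$, $s/\delta\to\infty$ and $(c-b(a))/\delta^n\to\zeta$, then for $0\le p\le2n-2$,
\[
\delta^{2n-1-p}\int_{U_s}\frac{\xi^p}{(b-c)^2}\to\cI_p(\zeta).
\]
In particular $|\int_{U_s}(b-c)^{-2}|\gtrsim\delta^{1-2n}$ if $R_0$ is large enough.
\end{lemma}

\begin{proof}
On $U_s$ we have $\ell\approx\rho$ and $\Lambda\approx\rho^n$. For (i), we only need to consider $\chi_zP$, and only when the interval of integration meets the middle half of $J_z$. In that case the right side is $\gtrsim A\,\Xi(y)\delta^{\mu+1-2n}$. Write
\[
\int\frac{\chi_zP}{(b-c)^2}=-\Big[\frac{\chi_zP}{b'(b-c)}\Big]+\int\frac{(\chi_zP/b')'}{b-c},
\]
and integrate by parts once more using \eqref{log}. Under the second alternative, we instead estimate the term containing $P'$ directly. Every term is $\lesssim A\,\Xi(y)\delta^{\mu+1-2n}$.

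For (ii), put $\xi=\delta Y$. Then $\delta^{-n}(b-b(a))\to B$ in $C^3_{\rm loc}$. Near the real zeros of $B-\zeta$, which are simple, we pass to the limit after the same two integrations by parts. Elsewhere we use dominated convergence. The last claim follows by compactness, since $\cI_0\ne0$.
\end{proof}

\section{The limiting absorption principle}\label{LAP}

We begin with the stability of the limiting flows.

\begin{lemma}\label{model}
Let $\mu\ge0$, $|\zeta|=1$ and $\Im\zeta\ge0$. Suppose that $U$ vanishes on $\p\Omega$, that $\int_\Omega|U'|^2+(\mu^2+\langle Y\rangle^{-2})|U|^2<\infty$, and that
\[
-U''+\mu^2U+\frac{B''U}{B-\zeta-i0}=0\quad\text{in }\Omega.
\]
Then $U=0$.
\end{lemma}

\begin{proof}
By a cutoff argument we may test the equation with $\overline U$. If $n=1$, then $B''=0$ and $\Omega$ is a half-line, so $U=0$. Let $n\ge2$, so that $BB''>0$ for $Y\neq0$. If $\Im\zeta>0$, multiply the tested equation by $\zeta$ and take the imaginary part. This gives
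\begin{equation}\label{arnold}
\Im\zeta\int\Big(|U'|^2+\mu^2|U|^2+\frac{BB''}{|B-\zeta|^2}|U|^2\Big)=0,
\end{equation}
so $U=0$.

Now let $\zeta=\pm1$. If $B-\zeta$ has no zero in $\Omega$, the potential is positive a.e.\ and $U=0$. Otherwise $B''$ has the sign of $\zeta$ at each zero $Y_0$, so the imaginary part of the tested equation gives $U(Y_0)=0$. Then $U''$ is locally integrable and $U\in C^1$. On the half-line that starts at $Y_0$ and points away from the origin the potential is positive, so $U=0$ there. Since $|U''|\lesssim|U|/|Y-Y_0|$ near each zero, Gronwall's inequality gives $U=0$ everywhere.
\end{proof}

Equip $H^1_0(I)$ with the norm
\[
\|v\|_c^2=\int_I|v'|^2+\ell^{-2}|v|^2,
\]
and let $\|\cdot\|_{c,*}$ be the dual norm. Note that $|v(y)|\lesssim\ell(y)^{1/2}\|v\|_c$.

\begin{lemma}\label{lap}
For all $k\ge1$, $|c|\le C_0$ with $\Im c>0$, and $v\in H^1_0(I)$, we have $\|v\|_c\lesssim\|\cL_cv\|_{c,*}$.
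\end{lemma}

\begin{proof}
{\bf Step 1: a G{\aa}rding inequality.} For large $R$ let
\[
E=\{k\rho\le R\}\setminus\{R\delta<|\xi|<1/R\},\qquad\mathfrak m=\sup_E\ell^{-1/2}|v|.
\]
Hardy's inequality gives $\int_{I_a}\rho^{-2}|v|^2\lesssim\int_{I_a}|v'|^2+\delta^{-1}|v(a)|^2$. We use it when $k\delta\le1$, in which case $a\in E$. Thus
\begin{equation}\label{hardy}
\|v\|_c^2\lesssim\int(|v'|^2+k^2|v|^2)+\mathfrak m^2,
\end{equation}
with a constant independent of $R$.

Let $V_0=(1-\sum\chi_z)V$, so that $|V_0|\lesssim(\rho\ell)^{-1}$. There are three regions.
\begin{itemize}
\item Where $k\rho>R$, we have $|V_0|\lesssim R^{-1}\ell^{-2}$.
\item Where $R\delta<|\xi|<1/R$, the same bound holds if $n=1$. If $n\ge2$, then $V_0=n(n-1)\xi^{-2}(1+O(1/R))$ has positive real part.
\item On $E$, we have $\int_E|V_0||v|^2\lesssim\mathfrak m^2\int_E\rho^{-1}\lesssim_R\mathfrak m^2$.
\end{itemize}
For the layers, Lemma \ref{loc}(i) and \eqref{layerint} give
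\[
\Big|\int\chi_zV|v|^2\Big|\lesssim\frac\ell\rho\,\|v\|_c\sup_{J_z}\ell^{-1/2}|v|.
\]
Either $J_z\subset E$, or $k\rho\gtrsim R$ on $J_z$. Combining these bounds with \eqref{hardy}, we get
\[
\|v\|_c^2\lesssim\|\cL_cv\|_{c,*}\|v\|_c+R^{-1}\|v\|_c^2+C_R\,\mathfrak m\|v\|_c.
\]
We fix $R$ large and conclude that $\|v\|_c\lesssim\|\cL_cv\|_{c,*}+\mathfrak m$.

{\bf Step 2: compactness.} If the lemma fails, there is a sequence $(k,c,v)$ with $\|v\|_c=1$ and $\|\cL_cv\|_{c,*}\to0$. By Step 1 there are points $y_0\in E$ with $|v(y_0)|^2\gtrsim\ell(y_0)$. We pass to subsequences freely. Near a simple zero of $b-\lambda$, the potential term converges along sequences that converge weakly in $H^1$. This follows from \eqref{log}, since the logarithms converge in $L^2$.

\emph{Case I: $\rho(y_0)\gtrsim1$.} Then $k$ is bounded, so we may take it constant. We have $c\to c_*$, and $v\to v_*\ne0$ weakly in $H^1_0$ and uniformly. Since $|v(a)|^2\lesssim\delta_a$, the limit vanishes at each $a\in S$ with $b(a)=c_*$. Away from these points it solves the limiting equation. So $c_*$ is an eigenvalue outside $b(I)$ or a generalized embedded eigenvalue, contrary to Assumption \ref{A}.

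\emph{Case II: $\rho(y_0)\to0$.} Then $y_0\in I_a$ for a fixed $a$, with $|y_0-a|\le R\delta$ and $\delta\to0$. We may assume that $k\delta\to\mu\le R$ and $(c-b(a))/\delta^n\to\zeta$. The functions $\delta^{-1/2}v(a+\delta Y)$ converge, locally uniformly and weakly in $H^1_{\rm loc}$, to a nonzero $U$ as in Lemma \ref{model}. This is again a contradiction.
\end{proof}

\section{Bounds on the Green's function}

Let $G(y,z)=G(z,y)$ be the Dirichlet Green's function of $\cL_c$. We first show that homogeneous solutions decay toward a point of $S$.

\begin{lemma}\label{inner}
Assume \eqref{srange}. Suppose that $\cL_cv=0$ on $U_s$, and that $v(a)=0$ if $a\in\p I$. Then $|v|\lesssim(\rho/s)^n\max_{\p U_s}|v|$ on $U_s$.
\end{lemma}

\begin{proof}
Let $A=\sup_{U_s}\rho^{-n}|v|$ and $A_0=s^{-n}\max_{\p U_s}|v|$. The function $P=(b-c)v'-b'v$ satisfies
\[
\Big(\frac v{b-c}\Big)'=\frac P{(b-c)^2},\qquad P'=k^2(b-c)v.
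\]
So Lemma \ref{sing}(i) applies to $P-P(a)$, with $\mu=2n+1$ and constant $Ck^2A$. It also applies to constants, with $\mu=0$.

Integrating over $U_s$ and using Lemma \ref{sing}(ii), we get $\delta^{1-2n}|P(a)|\lesssim A_0+k^2s^2A$. Integrating from an endpoint of $U_s$ to $y$, we then get
\[
|v(y)|\lesssim d\,\Xi\,(A_0+k^2s^2A)\lesssim\rho^n(A_0+k^2s^2A).
\]
Thus $A\lesssim A_0$ if $\theta_0$ is small.
\end{proof}

For a small constant $\eta>0$, define
\begin{equation}\label{K}
K(y,z)=e^{-\eta k|y-z|}\prod_{a\in S}\min\{t_a^{-n_a},t_a^{n_a-1}\},\qquad t_a=\frac{\sigma_a(z)}{\sigma_a(y)}.
\end{equation}
Then $K(y,y)=1$ and $K(y,z)K(z,z')\le K(y,z')$. Moreover, $K$ changes by a bounded factor when either variable moves by $\theta\ell$.

\begin{lemma}\label{green}
If $\eta$ is small enough, then $|G(y,z)|\lesssim\ell(z)K(y,z)e^{-\eta k|y-z|}$.
\end{lemma}

\begin{proof}
We use the conjugation argument of Combes and Thomas \cite{CT}. Since $k\le1/\ell$, conjugation by $e^{2\eta k|y-z|}$ changes $\cL_c$ by an operator of size $O(\eta)$ in the norms of Lemma \ref{lap}. A unit mass at $z$ has dual norm $\lesssim\ell(z)^{1/2}$. Hence
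\begin{equation}\label{G0}
|G(y,z)|\lesssim(\ell(y)\ell(z))^{1/2}e^{-2\eta k|y-z|}.
\end{equation}
By \eqref{basic}, the lemma asserts that \eqref{G0} holds with the extra factor $\prod_a\min\{t_a,1/t_a\}^{n_a-1/2}$.

Suppose that $\sigma_a(y)\ll\sigma_a(z)$, which can happen for at most one $a$. Take $s=\theta_0\sigma_a(z)/k$. Then \eqref{srange} holds, $y\in U_s$ and $z\notin U_s$. Lemma \ref{inner} gives
\[
|G(y,z)|\lesssim t_a^{-n_a}\max_{y_1\in\p U_s,\ y_1\ne a}|G(y_1,z)|.
\]
Here $\sigma_a(y_1)\approx\sigma_a(z)$, $\ell(y_1)\approx t_a\ell(y)$ and $|y-y_1|\lesssim1/k$. So this step gains the factor $t_a^{1/2-n_a}$. If $\sigma_{a'}(z)\ll\sigma_{a'}(y)$ for some $a'$, we argue in the same way in the variable $z$. An application of \eqref{G0} completes the proof.
\end{proof}

\section{Bounds on $\Psi$}\label{bounds}

In this section we assume that $\p_y^p\omega_0(a)=0$ for $p<m_a$, and we normalize
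\begin{equation}\label{M}
M:=\sum_{p=0}^{2N-1}k^{2N-2-p}\|\p_y^p\omega_0\|_{L^\infty}=1.
\end{equation}
In particular $|\p_y^p\omega_0|\le k^{p-j}$. We fix a value $c_0$ of the spectral parameter. \emph{All weights, layers and cutoffs are those of $c_0$. They are not differentiated in $c$, and all estimates are evaluated at $c=c_0$.}

\subsection{Removing the part that is affine in $c$}

\begin{lemma}\label{corr}
There is a function $\Theta(y,c)$, affine in $c$ and zero on $\p I$, such that $g=\omega_0-\cR_c\Theta$ satisfies
\begin{align}
|\p_y^p\p_c^qg|&\lesssim\rho^j\ell^{-p}\Lambda^{-q}&&\text{for }p+q\le3,\label{g1}\\
|g|&\lesssim\rho^j\big(\sqrt{k\rho}+\delta/\rho\big)&&\text{if }j=2n-2.\label{g2}
\end{align}
\end{lemma}

\begin{proof}
Where $k\rho\gtrsim1$, the function $\omega_0$ itself satisfies these bounds. So we take $\Theta=0$ on $I_a$ if $k\delta>1$. Let $k\delta\le1$. Fix a cutoff $\chi$ at scale $1/k$, supported in $\{|\xi|\le\theta/k\}\subset I_a$ and equal to $1$ for $|\xi|\le\theta/(2k)$. On its support $\ell\approx\rho$ and $\Lambda\approx\rho^n$.

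If $j=m_a$, put $h=0$. Otherwise $a$ is interior, $j=n$, and $\omega_0=O(|\xi|^{n-2})$. In that case let $h$ be the affine function of $y$ with $\omega_0-b''h=O(|\xi|^n)$. Then $|h|+k^{-1}|h'|\lesssim k^{-2}$ on the support of $\chi$. In both cases Taylor's formula shows that
\[
g_1:=\omega_0-\cR_c(-\chi h)=\omega_0-b''\chi h+(b-c)(\p_y^2-k^2)(\chi h)
\]
satisfies \eqref{g1}. If $j<2n-2$, we take $\Theta=-\chi h$.

Now let $j=2n-2$, so that $a$ is interior or $n=1$. Taylor's formula gives a constant $A_a=O(1)$ such that, on the support of $\chi$,
\[
g_1=A_a\xi^{2n-2}+O\big(\rho^{2n-2}(k\rho+\delta/\rho)\big).
\]
Let $\varphi=\frac12\chi\log\big(k^2(\xi^2+\delta^2)\big)$, and set
\begin{equation}\label{Theta}
\Theta=-\chi h+\frac{A_a}{(2n-1)\beta^2}(b-c)\varphi\quad(a\text{ interior}),\qquad\Theta=\frac{A_a}\beta\,\xi\varphi\quad(n=1).
\end{equation}
We have $|\varphi|\lesssim1+|\log k\rho|$ and $|\varphi^{(p)}|\lesssim\rho^{-p}$ for $p\ge1$. Where $\chi=1$, we have $\varphi'=\xi/(\xi^2+\delta^2)$. Now use the identities
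\begin{align*}
\cR_c((b-c)\varphi)&=((b-c)^2\varphi')'-k^2(b-c)^2\varphi,\\
\cR_c(\xi\varphi)&=(b-c)(\xi\varphi)''-(k^2(b-c)+b'')\xi\varphi.
\end{align*}
The first terms on the right equal $(2n-1)\beta^2\xi^{2n-2}$ and $\beta$ respectively, up to an error $O(\rho^{2n-2}(k\rho+\delta/\rho))$. In the second terms the logarithm comes with a factor $O(k\rho)$, so these terms are $O(\rho^{2n-2}\sqrt{k\rho})$. This gives \eqref{g2}. Each derivative in $y$ costs $\rho^{-1}$ and each derivative in $c$ costs $\rho^{-n}$, which gives \eqref{g1}.
\end{proof}

Let $\phi=\Psi-\Theta$. Then $\phi$ vanishes on $\p I$, and
\begin{equation}\label{phi}
\phi''=(k^2+V)\phi+\frac g{b-c},\qquad\p_c^2\phi=\p_c^2\Psi.
\end{equation}

\subsection{The weights}
Let $\alpha=1/(6N)$. For $0\le m\le3$ define
\begin{gather*}
w=\frac{\rho^j\ell^2}\Lambda,\qquad\widetilde\Lambda=\epsilon^\alpha\Lambda^{1-\alpha},\qquad w_m=w\widetilde\Lambda^{-m},\qquad W_m(y)=\sup_{z\in I}K(y,z)w_m(z),\\
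\Gamma_m(s)=s^{-m}(s/\epsilon)^{3\alpha},\qquad T_{a,m}=d_a^{\gamma_a}\Gamma_m(d_a).
\end{gather*}
By construction $K(y,z)W_m(z)\le W_m(y)$ and $W_1^2\le W_0W_2$. Let $\mathbf 1_*$ be the indicator function of $\{|\xi|\ge R_0\delta\}$.

\begin{lemma}\label{weights}
(i) With $t_a$ as in \eqref{K},
\[
K(y,z)w(z)\lesssim w(y)\prod_{a:\,j_a<2n_a-2}\min\{t_a,1/t_a\}.
\]
In particular $W_0\approx w$.

(ii) $W_p\widetilde\Lambda^{p-m}\lesssim W_m$ for $p\le m$.

(iii) For $m\in\{2,3\}$ we have, on $I_a$,
\[
W_m\lesssim w_m+\mathbf 1_*\,\ell\rho^{-n}T_{a,m}+\ell\rho^{n-1}\sum_{a'\ne a}T_{a',m}.
\]
\end{lemma}

\begin{proof}
On $I_a$ put $q_1=\rho/\ell$ and $q_2=\Lambda/\ell^n$. Then
\[
w_m=\epsilon^{-m\alpha}\ell^{e_{m,a}}q_1^jq_2^{-1-m(1-\alpha)},\qquad e_{m,a}=j+2-n-mn(1-\alpha)\le n.
\]
For $y,z\in I_a$ we have $q_1(z)\lesssim q_1(y)\langle k(y-z)\rangle$ and $q_2(z)\lesssim q_2(y)\langle k(y-z)\rangle^n$. To see the second bound when $k\rho\le1$ at one of the two points, use $1\le q_2\lesssim q_1^n$. Otherwise use $|b(y)-b(z)|\lesssim|y-z|(\rho(y)+|y-z|)^{n-1}$. Passing from cell to cell, we obtain for all $y,z\in I$
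\begin{equation}\label{temp}
K(y,z)w_m(z)\lesssim w_m(y)\prod_{a}\min\{t_a^{e_{m,a}-n_a},t_a^{e_{m,a}+n_a-1}\}.
\end{equation}
For $m=0$ the exponents are $j_a+2-2n_a$ and $j_a+1$, which proves (i). Part (ii) follows from (i) and the inequality
$\widetilde\Lambda(z)^{-p}\widetilde\Lambda(y)^{p-m}\le\widetilde\Lambda(z)^{-m}+\widetilde\Lambda(y)^{-m}$.

For (iii), let $y\in I_a$. If $t_{a'}\ge\theta$ for all $a'$, then \eqref{temp} gives $K(y,z)w_m(z)\lesssim w_m(y)$. Otherwise $t_{a'}<\theta$ for some $a'$. Then $z\in I_{a'}$, $k\rho(z)<\theta$ and $w_m(z)\approx\epsilon^{-m\alpha}\rho(z)^{e_{m,a'}}$. Since $m\ge2$ and $j_{a'}\le2n_{a'}-2$, we have $e_{m,a'}+n_{a'}-1<0$. As $\rho(z)\ge\delta_{a'}$, it follows that
\[
\rho(z)^{n_{a'}-1}w_m(z)\lesssim T_{a',m}.
\]
If $a'=a$, then $\mathbf 1_*(y)=1$ and $\rho(y)/\ell(y)\lesssim\langle k(y-z)\rangle$. Therefore
\[
K(y,z)\lesssim(\rho(z)/\ell(y))^{n-1}e^{-\eta k|y-z|}\lesssim\rho(z)^{n-1}\ell(y)\rho(y)^{-n}.
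\]
If $a'\ne a$, then $|y-z|\gtrsim1$. Therefore
\[
K(y,z)\lesssim(k\rho(z))^{n_{a'}-1}(k\ell(y))^ne^{-\eta k|y-z|}\lesssim\rho(z)^{n_{a'}-1}\ell(y)^n.
\]
This proves (iii).
\end{proof}

\subsection{The good derivative}
Let $\nu=\sum_z\chi_z/b'$ and $D=\p_c+\nu\p_y$. Then $|\nu^{(p)}|\lesssim\ell^{1-p}/\Lambda$ for $p\le4$, and $\nu=0$ near $\p I$. Put $\phi_m=D^m\phi$.

\begin{lemma}\label{good}
For $0\le m\le3$,
\begin{equation}\label{ind}
|\phi_m|\lesssim W_m,\qquad\ell|\phi_m'|\lesssim\sL W_m,\qquad\ell^2|\phi_m''|\lesssim\Xi W_m.
\end{equation}
In addition, $\ell^3|\phi'''|\lesssim\Xi^2w$.
\end{lemma}

\begin{proof}
{\bf Step 1: $m=0$.} We have $\phi(y)=-\int G(y,z)g(z)(b(z)-c)^{-1}dz$. Consider first the part with the cutoff $1-\sum\chi_z$. By Lemma \ref{green} and Lemma \ref{weights}(i), it is bounded by
\[
Cw(y)\int e^{-\eta k|y-z|}\,\frac{|g|}{\rho^j}\prod_{a:\,j_a<2n_a-2}\min\{t_a,1/t_a\}\,\frac{dz}{\ell(z)}.
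\]
This integral is $O(1)$. On $\{k\rho\ge1\}$ we use the exponential. On $I_a\cap\{k\rho\le1\}$ we use the factor $\min\{t_a,1/t_a\}$ if $j_a<2n_a-2$, and \eqref{g2} if $j_a=2n_a-2$.

On a layer $J_z$, Lemma \ref{loc}(ii) gives $|\p_{z'}G(y,z')|\lesssim K(y,z)\sL(z')$. By Lemma \ref{loc}(i) and \eqref{layerint}, the layer then contributes at most
\[
C(\rho^{j+1-n}\ell)(z)\,K(y,z)\approx K(y,z)w(z)\lesssim w(y).
\]
So $|\phi|\lesssim w$. Since $k^2+|V|\lesssim\ell^{-2}\Xi$, equation \eqref{phi} gives the bound on $\phi''$. Lemma \ref{loc}(ii) then gives the bound on $\phi'$. Differentiating \eqref{phi} once gives the bound on $\phi'''$.

{\bf Step 2: $m\ge1$.} Assume \eqref{ind} for all smaller indices. The function $D(b-c)=\sum\chi_z-1$ vanishes on the middle halves of the layers. Hence $|D^q(b-c)^{-1}|\lesssim\Lambda^{-q}/d$. With \eqref{basic} and \eqref{g1}, this gives for $q\le3$
\begin{equation}\label{DV}
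|D^qV|\lesssim\ell^{-2}\Xi\Lambda^{-q},\qquad\Big|D^q\frac g{b-c}\Big|\lesssim\ell^{-2}\Xi\Lambda^{-q}w.
\end{equation}
We have the commutation relations $\p_y^2D=(D+2\nu')\p_y^2+\nu''\p_y$ and $D\p_y=\p_yD-\nu'\p_y$. They give
\[
\phi_m''=D^m(\phi'')+\sum_{p<m}\big(A_{mp}D^p(\phi'')+B_{mp}\phi_p'\big),\qquad|A_{mp}|+\ell|B_{mp}|\lesssim\Lambda^{p-m}.
\]
The coefficients involve at most $m+1$ derivatives of $\nu$, so $b\in C^5$ suffices. Insert \eqref{phi} and use \eqref{DV}, the induction hypothesis and Lemma \ref{weights}(ii). We find
\begin{equation}\label{source}
|\cL_c\phi_m|\lesssim\ell^{-2}\,\Xi\sum_{p<m}\Lambda^{p-m}W_p\lesssim\ell^{-2}\,\Xi\,(\epsilon/\Lambda)^\alpha W_m.
\end{equation}
Since $\phi_m=0$ on $\p I$, Lemma \ref{green} yields
\[
|\phi_m(y)|\lesssim W_m(y)\int e^{-\eta k|y-z|}\,\Xi\,(\epsilon/\Lambda)^\alpha\,\frac{dz}{\ell(z)}.
\]
This integral is also $O(1)$. On the layers we use \eqref{layerint}. Off the layers $\Xi\lesssim1$; there we use the exponential if $k\rho\ge1$, and $\epsilon/\Lambda\lesssim(\delta/\rho)^n$ if $k\rho\le1$. The other two bounds in \eqref{ind} follow from \eqref{source} and Lemma \ref{loc}(ii).
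\end{proof}

\begin{proposition}\label{main6}
On $I_a$ we have, for $m\in\{2,3\}$,
\begin{align}
|\p_c^m\Psi|&\lesssim\rho^{j+2-2n}\Gamma_{m-1}(d)+\mathbf 1_*\rho^{1-n}T_{a,m}+\rho^n\sum_{a'\ne a}T_{a',m},\label{P1}\\
|\p_y\p_c^2\Psi|&\lesssim\rho^{j+1-n}\Gamma_2(d)+\mathbf 1_*\rho^{-n}T_{a,2}+\sL\sum_{a'\ne a}T_{a',2}.\label{P2}
\end{align}
\end{proposition}

\begin{proof}
The operators $D$ and $\nu\p_y$ commute, so we can expand $\p_c^m=(D-\nu\p_y)^m$. Lemma \ref{good} gives
\begin{align*}
|\p_c^2\phi|&\lesssim W_2+\sL W_1/\Lambda+w/(\Lambda d),\\
|\p_c^3\phi|&\lesssim W_3+\sL W_2/\Lambda+W_1/(\Lambda d)+w/(\Lambda d^2),\\
\ell|\p_y\p_c^2\phi|&\lesssim\sL W_2+W_1/d+w/d^2.
\end{align*}
We have $\sL/\Lambda\lesssim1/\widetilde\Lambda$ and $W_1/d\lesssim W_2+w/d^2$. By Lemma \ref{weights}(ii), the middle terms in each line are therefore bounded by the first and the last.

Now apply Lemma \ref{weights}(iii). For the local terms, use $w/\Lambda\le\rho^{j+2-2n}$, $w/\ell\le\rho^{j+1-n}$, $\sL\lesssim(\Lambda/\epsilon)^\alpha$, $\Lambda\ge d$, and the fact that $\Gamma_1,\Gamma_2$ are decreasing. For the term containing $\mathbf 1_*$, note that $\sL\approx1$ on its support.
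\end{proof}

\section{Proof of Theorem \ref{thm}}\label{final}

We first prove the bounds on $\psi$, $\psi'$ and $\omega$ for one Fourier mode, with $M=1$ and with $\tau\ge1$ in place of $t$. Let $\epsilon=1/\tau$, $y\in I_a$ and $r=|\xi|+\epsilon^{1/n}$. By \eqref{large}, the range $|c|\ge C_0$ contributes $O(1)$ to each integral below, which is acceptable. For $s=d$ or $s=d_{a'}$ we have
\begin{equation}\label{elem}
\int_{\Im c=\epsilon}s^\mu\Gamma_m(s)\,|dc|\lesssim\epsilon^{\mu+1-m}\qquad\text{if }\mu+3\alpha<m-1.
\end{equation}
Moreover $r\lesssim\rho\lesssim r(d/\epsilon)^{1/n}$, and $\rho\approx r$ on the support of $\mathbf 1_*$.

{\bf Step 1: the stream function.} We have $j+2-2n\le0$ and $\gamma_{a'}+3\alpha<2$ for all $a'$. So \eqref{inv}, \eqref{P1} with $m=3$, and \eqref{elem} give
\begin{equation}\label{psi}
|\psi|\lesssim\tau^{-2}r^{j+2-2n}+\tau^{-1-\gamma_a}r^{1-n}+\tau^{-1-\gamma}.
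\end{equation}
In \eqref{P2} we use the bounds
\begin{gather*}
\rho^{j+1-n}\lesssim r^{j+1-n}(d/\epsilon)^{1-1/n},\qquad\mathbf 1_*\rho^{-n}T_{a,2}\lesssim r^{j+1-n}\Gamma_2(d_a),\\
\sL\,T_{a',2}\lesssim\log(2+\tau)\,d_{a'}^{2\gamma/3}\Gamma_2(d_{a'}).
\end{gather*}
Then \eqref{inv} and \eqref{elem} give
\begin{equation}\label{dpsi}
|\psi'|\lesssim\tau^{-1}r^{j+1-n}+\tau^{-1-\gamma/2}.
\end{equation}

{\bf Step 2: the limiting profile.} Suppose that $y$ is not a critical point. By \eqref{psi}, $\psi(\cdot,y)$ is integrable in time. So \eqref{duh} gives $\omega=e^{-i\tau b}\omega_\infty+\omega_{\rm nloc}$, where
\begin{equation}\label{dec}
\omega_\infty=\omega_0+b''\Psi(y,b(y)+i0),\qquad\omega_{\rm nloc}=-ib''F,\qquad F(\tau)=\int_\tau^\infty e^{i(s-\tau)b}\psi(s)\,ds.
\end{equation}
On $\p I$ we have $\omega_\infty=\omega_0$. For interior $y$ we write
\[
\omega_0+b''\Psi=g+b''\phi+(b-c)(\Theta''-k^2\Theta).
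\]
As $c\to b(y)$ the last term tends to zero and $\rho\approx|\xi|$. Also $|g|+|b''\phi|\lesssim\rho^j$, because $w\le\rho^{j+2-n}$. Hence $|\omega_\infty|\lesssim|\xi|^j$.

If $n=1$ or $|\xi|\ge r_0$, integrating \eqref{psi} gives $|\omega_{\rm nloc}|\lesssim\tau^{-\gamma}$.

{\bf Step 3: the remainder near a critical point.} Let $n\ge2$ and $0<|\xi|\le r_0$. We choose $r_0$ so that $b(y)$ stays away from the values $b(a')\ne b(a)$. Then $\rho^n\lesssim d+d_{a'}$ for every $a'\in S$. Since $s\Gamma_2(s)$ is decreasing,
\[
\rho^nT_{a',2}/d\lesssim\Gamma_2(d_{a'})+\Gamma_2(d).
\]
Also $\mathbf 1_*\rho^{1-n}T_{a,2}/d\lesssim\rho^{j+2-2n}\Gamma_2(d_a)$. So \eqref{P1} gives, for every $\epsilon'\in(0,1]$,
\begin{equation}\label{N}
\mathcal N(\epsilon'):=\int_{\Im c=\epsilon'}\frac{|\p_c^2\Psi|}{d}\,|dc|\lesssim\frac1{\epsilon'}\big(|\xi|+\epsilon'^{1/n}\big)^{j+2-2n}.
\end{equation}

Put $\lambda=b(y)$. By Fubini's theorem, $\int_0^\infty e^{ic\tau}F\,d\tau=-Q(c)$, where
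\[
Q(c)=\frac{\Psi(y,c)-\Psi(y,\lambda+i0)}{c-\lambda}.
\]
Since $\psi(\cdot,y)$ is integrable, $(c-\lambda)\p_c\Psi\to0$ as $c\to\lambda$ along rays. An integration by parts therefore gives
\[
\p_c^2Q=\frac1{c-\lambda}\Big[\p_c^2\Psi(y,c)-2\int_0^1s\,(\p_c^2\Psi)(y,\lambda+s(c-\lambda))\,ds\Big].
\]
By Fourier inversion, $|F|\lesssim\epsilon^2\big[\mathcal N(\epsilon)+\int_0^1s\,\mathcal N(s\epsilon)\,ds\big]$. Hence
\begin{equation}\label{nloc}
|\omega_{\rm nloc}|\lesssim\epsilon\,|\xi|^{n-2}\int_0^1\big(|\xi|+(s\epsilon)^{1/n}\big)^{j+2-2n}ds.
\end{equation}
We must bound this by $C\epsilon r^{j-n}$. There are four cases.
\begin{itemize}
\item If $|\xi|\ge\epsilon^{1/n}$ or $j\ge n$, the bound is immediate.
\item If $|\xi|<\epsilon^{1/n}$ and $1\le j<n$, the right side is at most $\epsilon\int_0^1(s\epsilon)^{j/n-1}ds\lesssim\epsilon r^{j-n}$.
\item If $|\xi|<\epsilon^{1/n}$, $j=0$ and $n\ge3$, it is at most $|\xi|^{n-2}\int_0^\infty(|\xi|+s^{1/n})^{2-2n}ds\lesssim1\approx\epsilon r^{-n}$.
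\item If $|\xi|<\epsilon^{1/2}$, $j=0$ and $n=2$, then $a\in\p I$ and we argue directly. By \eqref{dpsi}, $|\psi(s,y)|\lesssim|\xi|s^{-1/2}$ for $s\ge1$. By Gronwall's inequality, $|\psi(s,y)|\lesssim1$ for $s\le1$. So \eqref{duh} gives $|\omega|\lesssim1$, and thus $|\omega_{\rm nloc}|\lesssim1\approx\epsilon r^{-2}$.
\end{itemize}
At a critical point $y=a$ we set $\omega_\infty=0$. The bound on $\omega_{\rm nloc}=\omega$ then follows from the continuity of $\omega$ in $y$.

{\bf Step 4: summation in $k$.} We now return to $t=\tau/k$. Replacing $t$ by $kt$ multiplies $r$ by a factor between $k^{-1/n}$ and $1$. Hence the right side of \eqref{psi} is at most $k^{-2/N}$ times that of \eqref{th1}. The other bounds are at most those in \eqref{th2} and \eqref{th3}.

Let $M_k$ be the quantity \eqref{M} for $\omega_{0k}$. By the Sobolev inequality,
\[
M_k\lesssim k^{-3/2}\sum_{p\le2N}k^{2N-p}\|\p_y^p\omega_{0k}\|_{L^2}.
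\]
So $\sum_{k\geq1}k^{1-2/N}M_k\lesssim\|\omega_0\|_{H^{2N}}$. Since $u^y_k=ik\psi_k$, Theorem \ref{thm} follows.

Corollary \ref{cor} follows because $\|r^q\|_{L^p(I_a)}\lesssim1+t^{-(q+1/p)/n}$ for $q\in\Z$ and $p\in\{2,\infty\}$. \qed

\section{Proofs of Theorem \ref{sharp} and Proposition \ref{C4}}

In this section $k$ is fixed, and constants may depend on $k$ and $\omega_0$.

\subsection{The limiting profile}
In cases (a) and (b) take $m_a=j$, and $m_{a'}=0$ for $a'\ne a$. Then $\Theta=0$ on $I_a$, so $|\Psi|\lesssim\rho^{j+2-n}$ there. Fix a small $s$, and let $c\to b(a)$.

The function $P=(b-c)\Psi'-b'\Psi$ satisfies $P'=\omega_0+k^2(b-c)\Psi$. Thus $P=P(a)+P_0+P_1$, where $P_0=\int_a^y\omega_0$ and $P_1$ satisfies the hypotheses of Lemma \ref{sing}(i) with $\mu=j+3$. Integrating $(\Psi/(b-c))'=P/(b-c)^2$ gives
\begin{equation}\label{match}
\Big[\frac\Psi{b-c}\Big]_{\p U_s}=P(a)\int_{U_s}\frac1{(b-c)^2}+\int_{U_s}\frac{P_0}{(b-c)^2}+O\Big(\int_{U_s}\rho^{j+3-2n}\Big).
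\end{equation}
For fixed $y\ne a$ and $c=b(y)+i\epsilon$, Lemma \ref{good} shows that $\epsilon\Psi'\to0$ as $\epsilon\to0$. So by \eqref{dec},
\begin{equation}\label{profP}
\omega_\infty(y)=\omega_0(y)-\frac{b''(y)}{b'(y)}\lim_{\epsilon\to0}P(y,b(y)+i\epsilon).
\end{equation}
Here $b''/b'=(n-1)\xi^{-1}(1+o(1))$. We let $\xi\to0$ from one side, with $c=b(y)+i\epsilon$ and $\epsilon$ tending to zero sufficiently fast. Then $\zeta={\rm sign}(b(y)-b(a))$, and $\xi/\delta\to Y_0$, where $B(Y_0)=\zeta$.

\begin{proof}[Proof of (a)]
The left side of \eqref{match} is bounded. Lemma \ref{sing}(i) applies to $P_0-A\xi^{j+1}/(j+1)$ with $\mu=j+2$. Multiply \eqref{match} by $\delta^{2n-2-j}$, which tends to zero, and use Lemma \ref{sing}(ii). We obtain
\[
\delta^{-j-1}P(a)\to-\frac A{j+1}\frac{\cI_{j+1}(\zeta)}{\cI_0(\zeta)}.
\]
By \eqref{profP},
\begin{equation}\label{limit}
\frac{\omega_\infty(y)}{A\xi^j}\to1-\frac{n-1}{j+1}\Big(1-\frac{\cI_{j+1}(\zeta)}{Y_0^{j+1}\cI_0(\zeta)}\Big).
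\end{equation}
If $a\in\p I$, then $j=0$. By \eqref{half}, the last quotient in \eqref{limit} is a positive multiple of $e^{\pm i\pi/n}$. So the limit is not real, and in particular not zero.

Let $a$ be interior. The roots in \eqref{res}, divided by $Y_0$, form a set $\mathcal Y$ of $n$-th roots of unity. The quotient equals
\[
\frac{j+2-n}{1-n}\cdot\frac{\sum_{Y\in\mathcal Y}Y^{j+2}}{\sum_{Y\in\mathcal Y}Y}.
\]
Since $n$ divides neither $1$ nor $j+2$, this is unchanged if $\mathcal Y$ is replaced by its complement. We have $1\in\mathcal Y$ exactly when $B'(Y_0)>0$, and $Y_0B'(Y_0)=n\zeta$. So we may take $\mathcal Y=\{e^{2\pi il/n}:0\le l<n/2\}$ if $\zeta=1$, and the conjugate set if $\zeta=-1$. Thus the limit is $\kappa_{n,j}$ or its conjugate.

Finally, if $n$ does not divide $p$, then
\[
s_p=\frac{1-(-1)^p}{1-e^{2\pi ip/n}}\quad(n\text{ even}),\qquad s_p=\frac1{1+(-e^{i\pi/n})^p}\quad(n\text{ odd}).
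\]
So $s_{j+2}=s_1$ only if $j+2\equiv1\pmod n$, that is, only if $j=n-1$. Hence $\kappa_{n,j}\ne0$. These formulas also give \eqref{kappa0}.
\end{proof}

\begin{proof}[Proof of (b)]
Let $\lambda=b(a)$. For small $y-a\ge0$, the Volterra equation
\[
f(y)=1+k^2\int_a^y(b(z)-\lambda)^{-2}\int_a^z(b-\lambda)^2f\,dz'\,dz
\]
has a solution $f=1+O(\xi^2)$, and $\cR_\lambda((b-\lambda)f)=0$. Let $\Psi_0=\chi(b-\lambda)f\,\mathbf 1_{\xi>0}$, where $\chi$ is a cutoff with small support that equals $1$ near $a$. Then $\omega_0:=\cR_\lambda\Psi_0$ belongs to $C^{2N}$. It is supported in $I_a$, in a region where $b\ne\lambda$.

By Lemma \ref{lap}, $\|\Psi\|_c$ stays bounded as $c\to\lambda$. As in Case I of that lemma, every limit of $\Psi-\Psi_0$ vanishes on $S_\lambda$ and solves \eqref{emb2}. So $\Psi\to\Psi_0$ uniformly. For small $s$ we have $P_0=0$ on $U_s$, and \eqref{match} gives
\[
\delta^{1-2n}P(a)\,\cI_0(\zeta)=1+O(s^2)+o(1).
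\]
As $s$ is arbitrary, $\delta^{1-2n}P(a)\to1/\cI_0(\zeta)$. Since $P(y)=P(a)+O(\delta^{2n+1})$, the claim follows from \eqref{profP}.
\end{proof}

\subsection{Lower bounds on the decay}

\begin{proof}[Proof of (c)]
For $\varphi\in C_c^3$ supported in the interior of $I$,
\begin{equation}\label{test}
\int\omega\varphi'=-\int\psi'(\varphi''-k^2\varphi)=\int\psi(\varphi'''-k^2\varphi').
\end{equation}
Let $R$ be large. Choose $y_\tau$ with $|y_\tau-a|=\xi_\tau:=(R/\tau)^{1/n}$, on a side where the limit in (a) or (b) is nonzero. Put $h=\xi_\tau/R$, and take
\[
\varphi=e^{i\tau b}\varphi_0((y-y_\tau)/h),\qquad0\le\varphi_0\in C_c^\infty(-1,1),\quad\varphi_0\not\equiv0.
\]
On its support $\tau|b'|\approx1/h$. So $|\varphi^{(q)}|\lesssim h^{-q}$ for $q\le3$, and $|\int e^{-i\tau b}\varphi'|\approx1$.

On the same set, $\omega_\infty=\omega_\infty(y_\tau)(1+O(1/R)+o(1))$, and $|\omega_{\rm nloc}|\lesssim\xi_\tau^j/R$ by \eqref{th3}. Fixing $R$ large, we get $|\int\omega\varphi'|\gtrsim\xi_\tau^j$ for large $\tau$. By \eqref{test} and H\"older's inequality,
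\[
\|\psi'\|_{L^p}\gtrsim\tau^{-(j+1+1/p)/n},\qquad\|\psi\|_{L^p}\gtrsim\tau^{-(j+2+1/p)/n}.
\]
Next take $\varphi=e^{i\tau b}\varphi_1$, with a fixed $\varphi_1$ that is supported away from $S$ and satisfies $\int\omega_\infty b'\varphi_1\ne0$. Then $|\int\omega\varphi'|\approx\tau$, and \eqref{test} gives $\|\psi'\|_{L^1}\gtrsim\tau^{-1}$ and $\|\psi\|_{L^1}\gtrsim\tau^{-2}$.
\end{proof}

\begin{proof}[Proof of (d)]
Take $m_a=2$ and $c=b(a)+i\epsilon$. By \eqref{Theta} and Lemma \ref{good},
\[
\Psi(a,c)=\frac{b(a)-c}{3\beta^2}\log\delta+O(\epsilon),\qquad\delta=\epsilon^{1/2}.
\]
By \eqref{ray},
\[
\Big|\int_0^\infty e^{ic\tau}\omega(\tau,a)\,d\tau\Big|=\Big|\frac{b''(a)\Psi(a,c)}{b(a)-c}\Big|\approx\log\frac1\epsilon.
\]
This is impossible if $\tau\,\omega(\tau,a)\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{C4}}
Let $a=1/2$ and $\xi=y-a$. Define $b$ by $b(a)=b'(a)=0$ and
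\[
b''=2+\xi^2\varsigma(\xi),\qquad\varsigma(\xi)=\frac{\mathbf 1_{\xi>0}}{\log(1/|\xi|)}.
\]
Then $b\in C^4$, and Assumption \ref{A}(2) holds by Remark \ref{examples}. Sections \ref{rep}--\ref{LAP} apply to this $b$, since they use \eqref{basic} only for $p\le3$.

Take $k=1$ and the Fourier coefficient $\omega_0=2\chi\cosh\xi$, where $\chi\in C_c^\infty(0,1)$ equals $1$ near $a$. Let $\phi=\Psi+\chi\cosh\xi$ and $g=\cR_c\phi$. Near $a$ we have $g=-\xi^2\varsigma\cosh\xi$. For small $c$, Lemma \ref{loc}(i) gives $\|g/(b-c)\|_{c,*}\lesssim1$. Hence $|\phi|\lesssim\rho^{1/2}$ by Lemma \ref{lap}.

As before, write $P=(b-c)\phi'-b'\phi=P(a)+P_0+P_1$ with $P_0=\int_a^yg$. Lemma \ref{sing}(i) applies to $P_0$ with $\mu=3$, and to $P_1$ with $\mu=7/2$. For $\xi>0$ we have $P_0=-\frac13\xi^3\varsigma\,(1+O(\varsigma))$, and $P_0=0$ for $\xi\le0$. For $\xi\ge R_0\delta$ we have $(b-c)^{-2}=\xi^{-4}(1+O(\xi^2+\delta^2/\xi^2))$. Therefore
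\[
\int_{U_s}\frac{P_0+P_1}{(b-c)^2}=-\frac13\int_{R_0\delta}^s\frac{\varsigma(\xi)}\xi\,d\xi+O(1)=-\frac13\log\log\frac1\delta+O(1).
\]
The values of $\phi/(b-c)$ on $\p U_s$ are bounded. So Lemma \ref{sing}(ii) gives $|P(a)|\approx\delta^3\log\log(1/\delta)$.

Now let $c=b(y)+i\epsilon$, with $\xi\ne0$ small and $\epsilon\to0$. Then $\delta\approx|\xi|$ and $P(y)=P(a)+O(\delta^3)$. Also $\epsilon\phi'(y)\to0$, by Lemma \ref{loc}(ii). By \eqref{ray},
\[
\epsilon\int_0^\infty e^{-\epsilon\tau}e^{i\tau b(y)}\omega(\tau,y)\,d\tau=\omega_0+b''\Psi=g-\frac{b''}{b'}\big(P+i\epsilon\phi'\big).
\]
For small $\epsilon$ the right side has modulus $\approx\xi^2\log\log(1/|\xi|)$. The upper limit of the modulus of the left side is at most $\limsup_{\tau\to\infty}|\omega(\tau,y)|$. This proves the proposition. \qed

\begin{thebibliography}{99}

\bibitem{BCZ} J. Bedrossian and M. Coti Zelati, Enhanced dissipation, hypoellipticity, and anomalous small noise inviscid limits in shear flows, Arch. Ration. Mech. Anal. 224 (2017).

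\bibitem{BCV} J. Bedrossian, M. Coti Zelati and V. Vicol, Vortex axisymmetrization, inviscid damping, and vorticity depletion in the linearized 2D Euler equations, Ann. PDE 5 (2019).

\bibitem{BM} J. Bedrossian and N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, Publ. Math. Inst. Hautes \'Etudes Sci. 122 (2015).

\bibitem{BCJ1} R. Beekie, S. Chen and H. Jia, Uniform vorticity depletion and inviscid damping for periodic shear flows in the high Reynolds number regime, arXiv:2403.13104.

\bibitem{BCJ2} R. Beekie, S. Chen and H. Jia, Optimal linear inviscid damping and vorticity depletion for non-monotonic shear flows, arXiv:2610.08912.

\bibitem{BG1} D. Bian and E. Grenier, Asymptotic behavior of solutions of the linearized Euler equations near a shear layer, arXiv:2403.13549.

\bibitem{BG2} D. Bian and E. Grenier, Singularities of Rayleigh equation, arXiv:2408.00977.

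\bibitem{Bouchet} F. Bouchet and H. Morita, Large time behavior and asymptotic stability of the 2D Euler and linearized Euler equations, Physica D 239 (2010).

\bibitem{CJWZ} Q. Chen, H. Jia, D. Wei and Z. Zhang, Asymptotic stability of the Kolmogorov flows at high Reynolds numbers, preprint (2025).

\bibitem{CT} J. M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Comm. Math. Phys. 34 (1973).

\bibitem{IIJ} A. D. Ionescu, S. Iyer and H. Jia, On the stability of shear flows in bounded channels, II: non-monotonic shear flows, Vietnam J. Math. 52 (2024), 851--882.

\bibitem{IJ} A. D. Ionescu and H. Jia, Linear vortex symmetrization: the spectral density function, Arch. Ration. Mech. Anal. 246 (2022).

\bibitem{IJacta} A. D. Ionescu and H. Jia, Non-linear inviscid damping near monotonic shear flows, Acta Math. 230 (2023), 321--399.

\bibitem{Jia} H. Jia, Linear inviscid damping near monotone shear flows, SIAM J. Math. Anal. 52 (2020).

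\bibitem{MZ} N. Masmoudi and W. Zhao, Nonlinear inviscid damping for a class of monotone shear flows in a finite channel, Ann. of Math. 199 (2024).

\bibitem{WZZ1} D. Wei, Z. Zhang and W. Zhao, Linear inviscid damping for a class of monotone shear flow in Sobolev spaces, Comm. Pure Appl. Math. 71 (2018).

\bibitem{WZZ2} D. Wei, Z. Zhang and W. Zhao, Linear inviscid damping and vorticity depletion for shear flows, Ann. PDE 5 (2019).

\bibitem{WZZ3} D. Wei, Z. Zhang and W. Zhao, Linear inviscid damping and enhanced dissipation for the Kolmogorov flow, Adv. Math. 362 (2020).

\end{thebibliography}

\end{document}
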